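\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cc}{\mathrm{cc}}
\newcommand{\acc}{\underline{\mathrm{cc}}}
\newcommand{\eval}{\mathrm{Eval}}
\title{Cheaper Number On the Forehead Protocols\\ and Larger Corner-Free Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Alman and Błasiok used the Laser method to show that a product of three Number On the Forehead permutation problems can be solved with communication about one third of its input length. We show that the product structure is unnecessary. For fixed $k\ge3$, every $k$-player permutation problem on $n$-bit inputs has a deterministic protocol of cost $n/k+O(\sqrt n)$, and the constant $1/k$ is optimal. For three players, the asymptotic cost per instance is always strictly below $n/3$.

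For problems coming from abelian groups, a random linear projection gives better protocols still, and with them new lower bounds for corner-free sets. We obtain corner-free subsets of $[N]^2$ of density $2^{-(c+o(1))\sqrt{\log N}}$ with $c=1.288\ldots$, improving on Green's $c=1.822\ldots$. We also improve the bounds of Christandl, Fawzi, Ta and Zuiddam from $7^m$ to $7.55^m$ over $\F_3^m$, and from $3.391^m$ to $3.399^m$ over $\F_2^m$.
\end{abstract}

\section{Introduction}

In the Number On the Forehead (NOF) model of Chandra, Furst and Lipton \cite{CFL83}, there are $k$ players and $k$ inputs, and the $i$-th player sees every input but the $i$-th. The model is closely tied to additive combinatorics. For an abelian group $G$, let $\eval_G$ be the three-player problem of deciding whether $x+y+z=0$. Its deterministic complexity is governed by the largest subset of $G\times G$ with no \emph{corner} $(x,y),(x+\delta,y),(x,y+\delta)$, $\delta\ne0$.

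The problem $\eval_G$ is an example of a \emph{permutation problem}: any $k-1$ inputs can be completed to an accepting instance in exactly one way. Such problems have constant randomized complexity, and they are among the main candidates for an explicit linear separation between randomized and deterministic communication. Polynomial separations are known \cite{KLM24,JLLOS25}. Here we ask how cheap deterministic protocols for these problems can be.

Alman and Błasiok \cite{AB23} observed that the three-player NOF promise is the matrix multiplication tensor. Using the Laser method, they proved that any three permutation problems $I,J,K$ with $n$-bit inputs satisfy
\begin{equation}\label{eq:AB}
\cc(I\otimes J\otimes K)\le(1+o(1))n .
\end{equation}
Hence many instances of one problem can be solved with $(1+o(1))n/3$ bits each, and every abelian group power $G^m$ has corner-free sets of size $|G|^{(5/3-o(1))m}$. They also showed that a single instance of a random permutation problem needs $n/3-O(1)$ bits. The general upper bound for a single instance remained at about $n/2$ (see \cite{CFTZ22,AB23}).

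More is known for specific groups. For $\Z_N$, Behrend's construction \cite{Beh46} gives cost $(c+o(1))\sqrt{\log N}$ with $c=2.828\ldots$. Linial and Shraibman \cite{LS21} reduced this to $c=2.402\ldots$, and Green \cite{Gre21} to $c=1.822\ldots$. Hunter \cite{Hun22} then improved the lower-order terms in Green's corner-free sets. Behrend's bound for progression-free sets has since been improved \cite{EHPS24,ER26}, but to our knowledge Green's constant has remained the best for corners. Over $\F_2^m$ and $\F_3^m$, the best corner-free sets we know of have size $39^{m/3-o(m)}$ and $7^{m-o(m)}$, and are due to Christandl, Fawzi, Ta and Zuiddam \cite{CFTZ22}.

\subsection{Our contributions}

We strengthen \eqref{eq:AB} for general problems, and we improve each of the bounds above for specific groups. All logarithms are base $2$ unless written $\ln$.

\paragraph{Optimal Protocols for a Single Instance}
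For fixed $k\ge3$, every $k$-player permutation problem with $n$-bit inputs has deterministic complexity at most $n/k+O(\sqrt n)$, and almost all of them need $n/k-O(1)$ (Theorem~\ref{thm:single}). Applying the case $k=3$ to $I\otimes J\otimes K$ recovers \eqref{eq:AB}. For larger $k$, the earlier bounds were about $n/(k-1)$ for $\eval$ problems \cite{CFTZ22} and $\Omega(n/k)$ for random problems \cite{LPS19}.

The proof uses the random homomorphism method \cite{FKP15}. The closest earlier result is due to Nie, Spiro and Verstra\"ete \cite[Proposition 3.1]{NSV21}, who were studying loose triangles in hypergraphs. Applied to a Latin square, it gives one independent set of size $N^{5/3-o(1)}$. We use their idea to color the whole problem, for any number of players.

\paragraph{Asymptotic Communication Below One Third}
Every three-player permutation problem has asymptotic complexity at most $n/3-0.07$ (Theorem~\ref{thm:amortized}). This replaces the positive error term of \cite{AB23} by a negative constant.

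\paragraph{Cyclic Groups and Exactly-$N$}
We solve $\eval_{\Z_N}$ and Exactly-$N$ with $c\sqrt{\log N}+O(\log\log N)$ bits, where
\[
c=2\sqrt{\log(4/3)}=1.288\ldots
\]
(Theorem~\ref{thm:cyclic}). This is Green's constant divided by $\sqrt2$, and it gives the corresponding improvement for corner-free subsets of $[N]^2$.

Digit constructions identify $[N]$ with a cube in $\Z^D$, and the sum of two points of a cube stays in the cube with probability about $(3/4)^D$. For a Euclidean ball the probability is about $(3/4)^{D/2}$. A ball does not tile, so it is not a set of digit vectors. Our observation is that it need not be one. Independence in the matrix multiplication tensor survives any relabeling of the inputs, so it suffices to have a homomorphism to the group that is mostly injective on the ball. A random homomorphism has this property (Lemma~\ref{lem:project}).

Averaging over linear maps is a standard device, for instance in lattice coding \cite{Loe97}. Random homomorphisms in the other direction, from $\Z$ to a torus, appear in \cite{GW10,Hun22}.

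\paragraph{Powers of a Fixed Group}
The same projection turns any non-uniformity in a small construction into a better exponent (Theorem~\ref{thm:powers}). For large $m$ we get corner-free sets of size $7.55^m$ over $\F_3^m$ and $3.399^m$ over $\F_2^m$. The latter gain is small, and it starts from the construction of \cite{CFTZ22}. For every abelian $G$, the exponent $5/3$ of \cite{AB23} becomes $1.7653$.

Over $\F_p^m$ with $p$ large we reach density about $(\sqrt3/2)^m\approx0.866^m$, whereas Green's digit condition gives $(3/4)^m$. By comparison, progression-free subsets of $\F_p^m$ have density at most $J(p)^m$, where $J(p)\to0.8414\ldots$ \cite{EG17,BCC17}. So for large $p$, the largest corner-free sets are exponentially denser than all progression-free sets.

\section{Preliminaries}

We identify a problem with its set of accepting inputs $S\subset X_1\times\cdots\times X_k$. We call $S$ \emph{linear} if any two of its members differ in at least two coordinates. A permutation problem is a subset of $[N]^k$ meeting every axis-parallel line exactly once. It has $n$-bit inputs if $N=2^n$.

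\begin{definition}
A \emph{star} in $S$ with center $x\in X_1\times\cdots\times X_k$ is a tuple of members $s^1,\dots,s^k\in S$ such that $s^i$ agrees with $x$ outside coordinate $i$. It is \emph{trivial} if every $s^i$ equals $x$. A set is \emph{independent} if all its stars are trivial. We write $\alpha(S)$ for the largest size of an independent subset of $S$, and $\chi(S)$ for the least number of independent subsets covering $S$.
\end{definition}

For $k=3$, the independent subsets of $[N]^3$ are exactly the zeroing outs of the matrix multiplication tensor $\langle N,N,N\rangle$ to identity tensors, so this notation agrees with \cite{AB23}.

We will use three immediate consequences of the definition. Independence is preserved when the values occurring in each coordinate are renamed injectively. In a linear set, the center determines the star. Finally, a nontrivial star in a linear set has $s^i_i\ne x_i$ for \emph{every} $i$: if some $s^i=x$, then $x\in S$, and linearity forces all $s^j=x$.

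\paragraph{Communication complexity}
We write $\cc(I)$ for the deterministic NOF complexity of $I$.

\begin{fact}[\cite{CFL83,LPS19,AB23}]\label{fact:cc}
If $I$ is linear, then $\log\chi(I)\le\cc(I)\le\lceil\log\chi(I)\rceil+k$.
\end{fact}

In the protocol, each player completes their view to a member of $I$. One player announces the color of their completion, and the others compare it with theirs.

The product $S\otimes S'$ consists of pairs of instances that are both accepting. A star in the product is a pair of stars, so $\chi(S\otimes S')\le\chi(S)\chi(S')$. The \emph{asymptotic complexity} of $I$ is $\acc(I)=\lim_m\cc(I^{\otimes m})/m$.

\paragraph{Corners}
A star in $\eval_G$ has the form
\begin{equation}\label{eq:star}
s^1=(x+\delta,y,z),\quad s^2=(x,y+\delta,z),\quad s^3=(x,y,z+\delta),
\end{equation}
where $\delta=-(x+y+z)$. Dropping the last coordinate therefore identifies independent subsets of $\eval_G$ with corner-free subsets of $G\times G$. We write $r(G)=\alpha(\eval_G)$.

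\paragraph{Blocks and symmetry}
The next two lemmas appear in essentially this form in \cite{AB23}. Given maps $h_i:X_i\to Y_i$, let $h=(h_1,\dots,h_k)$. The sets $S\cap h^{-1}(y)$ are the \emph{blocks} of $S$.

\begin{lemma}\label{lem:block}
$\chi(S)\le\chi(h(S))\cdot\max_y\chi(S\cap h^{-1}(y))$.
\end{lemma}
\begin{proof}
Color $s$ by the color of $h(s)$ together with the color of $s$ inside its block. The map $h$ sends stars to stars. By the first color, a monochromatic star has trivial image, so it lies in one block. By the second color, it is trivial.
\end{proof}

\begin{lemma}\label{lem:sym}
Suppose the tuples of permutations of $X_1,\dots,X_k$ that preserve $S$ act transitively on $S$. Then $\chi(S)\le1+\frac{|S|}{\alpha(S)}\ln|S|$. This applies to $\eval_G$, using translations.
\end{lemma}
\begin{proof}
Take $K>\frac{|S|}{\alpha(S)}\ln|S|$ independent uniformly random images of a largest independent set. The expected number of uncovered elements is $|S|(1-\alpha(S)/|S|)^K<1$.
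\end{proof}

\paragraph{Potentials}
For $k=3$ we use combinatorial degenerations \cite{Str87}, in the form developed in \cite{CFTZ22}. A \emph{potential} on $S$ is a triple of functions $u_1,u_2,u_3:S\to\Z$ such that $u_1(s^1)+u_2(s^2)+u_3(s^3)$ is zero on trivial stars and positive on all other stars. Adding potentials gives a potential on a product.

\begin{lemma}[\cite{CFTZ22}]\label{lem:potential}
If a finite set $S$ has a potential, then every $A\subset S^{\otimes m}$ has an independent subset of size $|A|/O_S(m^2)$.
\end{lemma}
\begin{proof}
Let $U_i$ be the sum of $u_i$ over the $m$ factors. The pair $(U_1,U_2)$ takes $O_S(m^2)$ values and determines $U_3=-U_1-U_2$. Keep the most common value on $A$. Any star in the resulting set has $\sum_iU_i(s^i)=0$, so it is trivial.
\end{proof}

\begin{fact}\label{fact:integer}
Every set of triples $(a,b,c)\in(\Z^D)^3$ with $a+b+c=0$ has the potential $u_1=u_2=\|a-b\|^2$, $u_3=-2\|a-b\|^2$. In particular, it is independent if $\|a-b\|^2$ is constant on it.
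\end{fact}
\begin{proof}
On the star \eqref{eq:star}, with $w=x-y$, the sum is $\|w+\delta\|^2+\|w-\delta\|^2-2\|w\|^2=2\|\delta\|^2$.
\end{proof}

The following is the explicit degeneration behind the bound $39^{m/3}$.

\begin{fact}[{\cite[Section 2]{CFTZ22}}]\label{fact:39}
Some $39$-element subset of $\eval_{\F_2^3}$ has a potential.
\end{fact}

\section{Protocols for permutation problems}

\subsection{Random blocks give an optimal protocol for a single instance}

\begin{theorem}\label{thm:single}
Fix $k\ge3$. Every $k$-player permutation problem $I$ with $n$-bit inputs satisfies
\[
\cc(I)\le n/k+O(\sqrt n).
\]
All but a $o(1)$ fraction of these problems satisfy $\cc(I)\ge n/k-O(1)$.
\end{theorem}

We begin with the standard coloring of the outer structure.

\begin{lemma}\label{lem:cube}
For fixed $k\ge3$, we have $\chi([t]^k)\le t\cdot2^{O(\sqrt{\log t})}$.
\end{lemma}
\begin{proof}
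Random translates of Behrend's set give a coloring $\kappa$ of $[k^2t]$ with $2^{O(\sqrt{\log t})}$ colors and no monochromatic nontrivial three-term progression \cite{Beh46,CFL83}. Color $x\in[t]^k$ by the pair $\big(\sum_jx_j,\ \kappa(\sum_jjx_j)\big)$.

Consider a monochromatic star $s^i=x+\delta_ie_i$. The first component shows that all $\delta_i$ equal some $\delta$. The numbers $\sum_jjx_j+i\delta$, for $i\in[k]$, then form a progression that is monochromatic under $\kappa$. Hence $\delta=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:single}]
Let $t=\lceil(2N)^{1/k}\rceil$, and choose $h_1,\dots,h_k:[N]\to[t]$ independently and uniformly at random. Call $s\in I$ \emph{bad} if it is the first member $s^1$ of a nontrivial star contained in one block, and \emph{good} otherwise.

For fixed $s$ there are $N-1$ nontrivial stars with $s^1=s$, one for each choice of the first coordinate of the center $x$. Each has $s^i_i\ne x_i$ for all $i$. It lies in one block only if $h_i(s^i_i)=h_i(x_i)$ for all $i$, which has probability $t^{-k}$. Thus $s$ is bad with probability at most $N/t^k\le1/2$.

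The good elements of any block form an independent set. By Lemma~\ref{lem:block}, the set of all good elements has chromatic number at most $\chi([t]^k)$. Now make $(k-1)n+1$ independent choices of $h$. Since $|I|=2^{(k-1)n}$, with positive probability every element is good for at least one choice. Therefore
\[
\chi(I)\le\big((k-1)n+1\big)\,\chi([t]^k)\le2^{n/k+O(\sqrt n)} ,
\]
and Fact~\ref{fact:cc} gives the upper bound.

The lower bound is the counting argument of \cite{LPS19,AB23}, with the constant tracked. Given a proper coloring of $I$ with $2^d$ colors, label each axis-parallel line by the color of the member of $I$ on it. A point belongs to $I$ exactly when its $k$ lines have the same label. So at most $2^{dkN^{k-1}}$ problems have $\chi\le2^d$. Keevash \cite{Kee18} showed that there are $(N/e^{k-1}+o(N))^{N^{k-1}}$ permutation problems in total. For $d\le n/k-C$ with $C$ a large constant, the first number is a $o(1)$ fraction of the second.
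\end{proof}

\subsection{The asymptotic complexity is always below one third}

\begin{theorem}\label{thm:amortized}
Every three-player permutation problem $I$ with $n$-bit inputs, $n\ge1$, satisfies
\[
\acc(I)\le\frac{n-1}3+\log\frac65<\frac n3-0.07 .
\]
\end{theorem}

The protocol of \cite{AB23} makes one input of each instance public. We stop one bit earlier, when that input is known to lie in a pair $P$. We then show that finishing costs less than $1/3$ of a bit per instance.

Let $I_{i,P}=\{s\in I:s_i\in P\}$, and take $i=1$ for the description. View $(x,y,z)\in I_{1,P}$ as an edge $yz$ of a bipartite graph. This graph is a union of two disjoint perfect matchings, so it splits into even cycles of length at least $4$. In a nontrivial star of $I_{1,P}$, the edges $s^2$ and $s^3$ are the two neighbors of $s^1$ on its cycle. In particular, every star lies within one cycle.

Let $C_\ell$ be the set of triples forming a cycle of length $\ell$. Up to renaming values, it depends only on $\ell$.

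\begin{lemma}\label{lem:cycle}
For each even $\ell\ge4$, we have $\chi(C_\ell^{\otimes m})\le(6/5)^m\cdot O_\ell(m^3)$.
\end{lemma}
\begin{proof}
The symmetries of the cycle that preserve its two sides are transitive on edges, and each one preserves or swaps the two matchings. So Lemma~\ref{lem:sym} applies to $C_\ell^{\otimes m}$. It suffices to find an independent set of density $(5/6)^m/O_\ell(m^2)$.

For $\ell\ge6$, number the edges $0,\dots,\ell-1$ in cyclic order and delete edge $0$. Each remaining nontrivial star has $s^1=j$ and $\{s^2,s^3\}=\{j-1,j+1\}$. Hence $u_1(j)=-2j^2$, $u_2(j)=u_3(j)=j^2$ is a potential. Apply Lemma~\ref{lem:potential}, noting that $(\ell-1)/\ell\ge5/6$.

The set $C_4$ is a copy of $\eval_{\F_2}$. Here we group the factors in threes, losing a constant factor on the at most two left over. Fact~\ref{fact:39} and Lemma~\ref{lem:potential} give the claim, since $39/64>(5/6)^3$.
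\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:amortized}]
Partition $[N]$ into $N/2$ pairs, and split $3m$ instances into three groups of $m$. Let $h_i$ record, for each instance in the $i$-th group, which pair contains its $i$-th input. Each $h_i$ takes $t=(N/2)^m$ values.

Every block of $I^{\otimes3m}$ is a product of $3m$ sets of the form $I_{i,P}$. It is therefore a disjoint union of products of $3m$ cycles. Each star lies within one of these products, so they can all reuse the same colors.

In one such product, group the cycles by direction $i$ and by length. There are at most $3N$ groups, so Lemma~\ref{lem:cycle} bounds the chromatic number by $(6/5)^{3m}(m+1)^{O_N(1)}$. Lemmas~\ref{lem:block} and~\ref{lem:cube} now give
\[
\log\chi(I^{\otimes3m})\le m(n-1)+3m\log(6/5)+O_N(\sqrt m).
\]
Divide by $3m$ and let $m\to\infty$.
\end{proof}

\subsection{Random projections give a better protocol for cyclic groups}

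Put $\lambda=\log(4/3)$ and $c=2\sqrt\lambda=1.288\ldots$. Exactly-$N$ is the problem of deciding whether $x,y,z\in[N]$ sum to $N$.

\begin{theorem}\label{thm:cyclic}
Let $N$ be any sufficiently large integer and $n=\log N$. Both $\eval_{\Z_N}$ and Exactly-$N$ have deterministic complexity at most $c\sqrt n+O(\log n)$. Moreover, $[N]^2$ has a corner-free subset of size
\[
\Omega\big(N^2\,2^{-c\sqrt n}/n\big).
\]
\end{theorem}

The key lemma says that only the number of values used in each coordinate matters, and not the dimension of the space containing them.

\begin{lemma}[Projection]\label{lem:project}
Let $p$ be prime, and let $S\subset\eval_{\F_p^D}$ be independent. If each of the three coordinates takes at most $p^m/6$ values on $S$, then $r(\F_p^m)\ge|S|/2$.
\end{lemma}
\begin{proof}
Let $U_i$ be the set of values of coordinate $i$, and choose a uniformly random linear map $\varphi:\F_p^D\to\F_p^m$. Let $U_i'$ consist of those $a\in U_i$ for which no other element of $U_i$ has image $\varphi(a)$.

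Two distinct vectors collide with probability $p^{-m}$. So each $a\in U_i$ lies outside $U_i'$ with probability at most $1/6$. Hence, for some $\varphi$, the set $S'=S\cap(U_1'\times U_2'\times U_3')$ has size at least $|S|/2$.

Apply $\varphi$ to all three coordinates of $S'$. By linearity, the image lies in $\eval_{\F_p^m}$. Since $\varphi$ is injective on each $U_i'$, the image is $S'$ with its values renamed. It is therefore independent and has size $|S'|$.
\end{proof}

We apply this to lattice points in a ball. Let $v_D$ be the volume of the unit ball in $\mathbb R^D$.

\begin{lemma}\label{lem:ball}
Let $D\ge2$, $\rho>2\sqrt D$ and $V=v_D\rho^D$. Let $B$ be the set of points of $\Z^D$ of norm at most $\rho-\sqrt D$, and let $T$ be the set of triples in $B^3$ with sum zero. Then $|B|\le V$ and
\[
|T|\ge\Big(1-\frac{2\sqrt D}{\rho}\Big)^{2D}\cdot\frac{(3/4)^{D/2}}{2D}\cdot V^2 .
\]
\end{lemma}
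\begin{proof}
The unit cubes centered at the points of $B$ lie in the ball of radius $\rho$. This gives $|B|\le V$.

Let $K$ be the set of real pairs $(a,b)$ with $\|a\|,\|b\|,\|a+b\|\le1$. Fix $a\ne0$ in the unit ball and put $e=a/\|a\|$. The convex set $\{b:(a,b)\in K\}$ contains the two points $-a/2\pm e/2$. It also contains every $-a/2+w$ with $w\perp e$ and $\|w\|\le\sqrt3/2$. So it contains a double cone of volume
\[
\frac{v_{D-1}(\sqrt3/2)^{D-1}}{D}\ge\frac{v_D(3/4)^{D/2}}{2D},
\]
where we used $v_D\le2v_{D-1}$. Integrating over $a$ gives $\mathrm{vol}(K)\ge v_D^2(3/4)^{D/2}/(2D)$.

Rounding $a$ and $b$ to nearest lattice points moves each of $a$, $b$, $a+b$ by at most $\sqrt D$. Thus every point of $(\rho-2\sqrt D)K$ rounds to the first two entries of a member of $T$. The set of points rounding to a given pair has volume $1$, so $|T|\ge(\rho-2\sqrt D)^{2D}\,\mathrm{vol}(K)$.
\end{proof}

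\begin{proof}[Proof of Theorem~\ref{thm:cyclic}]
Choose a prime $q\in[N,2N]$. Put $D=\lceil2\sqrt{(\log q)/\lambda}\,\rceil$, and choose $\rho$ so that $v_D\rho^D=q/6$. Comparing the ball with its circumscribed and inscribed cubes gives
\[
\tfrac12(q/6)^{1/D}\le\rho\le\tfrac12\sqrt D\,q^{1/D}.
\]
Thus $D=\Theta(\sqrt n)$ and $\rho=2^{\Theta(\sqrt n)}$. For large $N$ we have $\rho<q/2$ and $(1-2\sqrt D/\rho)^{2D}\ge1/2$.

Take $B$ and $T$ from Lemma~\ref{lem:ball}. On $T$, the integer $\|a-b\|^2$ takes at most $4\rho^2+1\le2Dq^{2/D}$ values. Let $S$ be its largest level set, which is independent by Fact~\ref{fact:integer}.

Reduction modulo $q$ is injective on $B$, so we may regard $S$ as an independent subset of $\eval_{\F_q^D}$. Each coordinate takes at most $|B|\le q/6$ values. Lemma~\ref{lem:project}, with $p=q$ and $m=1$, gives
\[
\frac{r(\Z_q)}{q^2}\ge\Omega\Big(\frac{(3/4)^{D/2}\,q^{-2/D}}{D^2}\Big)=\Omega\big(2^{-c\sqrt n}/n\big).
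\]
The last step uses
\[
\frac{\lambda D}2+\frac{2\log q}D\le2\sqrt{\lambda\log q}+\frac\lambda2=c\sqrt n+O(1).
\]

Some translate of a largest corner-free subset of $\Z_q^2$ has at least this density on $[N]^2$. A corner in $[N]^2$ has $0<|\delta|<q$, so it remains a corner modulo $q$. This proves the claim about $[N]^2$.

By Lemma~\ref{lem:sym}, $\chi(\eval_{\Z_q})=O(n^22^{c\sqrt n})$. The triples in $[N]^3$ with any one fixed integer sum embed into $\eval_{\Z_q}$, by reducing modulo $q$ and translating one coordinate. Exactly-$N$ is one such set, and $\eval_{\Z_N}$ is a union of three. Fact~\ref{fact:cc} completes the proof.
\end{proof}

\subsection{Larger corner-free sets in powers of a fixed group}

\begin{theorem}\label{thm:powers}
For every finite abelian group $G$, as $m\to\infty$,
\[
r(G^m)\ge|G|^{(\theta-o(1))m}\qquad\text{and}\qquad\acc(\eval_G)\le(2-\theta)\log|G|,
\]
where $\theta=1.7653$ in general and $\theta=1.8401$ if $|G|$ is odd. In particular, $r(\F_2^m)\ge3.399^m$ and $r(\F_3^m)\ge7.55^m$ for large $m$. Furthermore, as the prime $p$ tends to infinity,
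\[
\acc(\eval_{\F_p})\le\tfrac12\log(4/3)+o(1).
\]
Equivalently, $\lim_m r(\F_p^m)^{1/m}\ge(\sqrt3/2-o(1))\,p^2$.
\end{theorem}

By Fact~\ref{fact:cc} and Lemma~\ref{lem:sym},
\[
\acc(\eval_G)=2\log|G|-\lim_m\tfrac1m\log r(G^m),
\]
so the two forms of each statement are equivalent.

In \cite{CFTZ22}, a set $S\subset\eval_{\F_p^d}$ with a potential gives the exponent $\log|S|/\log p^d$. Projection lets us replace both logarithms by entropies. We write $H$ for Shannon entropy.

\begin{lemma}\label{lem:entropy}
Suppose $S\subset\eval_{\F_p^d}$ has a potential. Let $\mu$ be a distribution on $S$ with marginals $\mu_1,\mu_2,\mu_3$, and suppose $h=\frac13\sum_iH(\mu_i)>0$. Then
\[
r(\F_p^m)\ge p^{(H(\mu)/h-o(1))m}.
\]
\end{lemma}
\begin{proof}
Replace $S$ and $\mu$ by the products of their three cyclic shifts. The new set has a potential, the new distribution has entropy $3H(\mu)$, and each of its marginals has entropy $3h$. So we may assume that $H(\mu_i)=h$ for all $i$.

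Fix $\varepsilon>0$ and let $L=\lfloor(m\log p-3)/(h+\varepsilon)\rfloor$. Let $A$ consist of those $s=(s_1,s_2,s_3)\in S^{\otimes L}$ with
\[
\mu^{\otimes L}(s)\le2^{-L(H(\mu)-\varepsilon)}\qquad\text{and}\qquad\mu_i^{\otimes L}(s_i)\ge2^{-L(h+\varepsilon)}\quad(i=1,2,3).
\]
By the law of large numbers, $\mu^{\otimes L}(A)\ge1/2$ for large $m$. Hence $|A|\ge2^{L(H(\mu)-\varepsilon)-1}$. Each coordinate takes at most $2^{L(h+\varepsilon)}\le p^m/8$ values on $A$.

Lemmas~\ref{lem:potential} and~\ref{lem:project} give $r(\F_p^m)\ge|A|/O_S(L^2)$. Let $m\to\infty$, and then $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:powers}]
\emph{Odd primes.} Let $S$ be the seven triples in $\{-1,0,1\}^3$ with integer sum zero. This set has a potential by Fact~\ref{fact:integer}, and it embeds in $\eval_{\F_p}$ for every odd $p$. Give $(0,0,0)$ probability $1/3$ and each other triple probability $1/9$. Every marginal is $(2/9,5/9,2/9)$, so
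\[
\frac{H(\mu)}h=\frac{\frac53\log3}{\frac59\log\frac95+\frac49\log\frac92}>1.8401 .
\]
Apply Lemma~\ref{lem:entropy}, and note that $3^{1.8401}>7.55$.

\emph{The prime $2$.} Let $S$ be the set from Fact~\ref{fact:39}, and put $\theta=1.7653$. In each coordinate, one of the eight values is used by at most four of the $39$ triples. Let $w_i:\F_2^3\to\mathbb R$ equal $4/5$ at such a value for coordinate $i$, and $1$ elsewhere. Since $\prod_iw_i\ge1-\sum_i(1-w_i)$,
\[
Z:=\sum_{s\in S}w_1(s_1)w_2(s_2)w_3(s_3)\ge39-\tfrac{12}5=36.6 .
\]
Let $\mu(s)=w_1(s_1)w_2(s_2)w_3(s_3)/Z$. Then
\[
H(\mu)=\log Z-\sum_i\E_\mu\log w_i(s_i).
\]
Put $W=7+(4/5)^{3/\theta}<7.6845$. Gibbs' inequality, applied against the distribution $w_i^{3/\theta}/W$, gives
\[
H(\mu_i)\le\log W-\tfrac3\theta\,\E_\mu\log w_i(s_i).
\]
Therefore $H(\mu)-\theta h\ge\log Z-\theta\log W$. This is positive because $7.6845^{1.7653}<36.6$. Apply Lemma~\ref{lem:entropy}, and note that $2^{1.7653}>3.399$.

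\emph{General groups.} For a subgroup $G'\le G$, apply Lemma~\ref{lem:block} to the quotient map $G^m\to(G/G')^m$. Each nonempty block is a translate of $\eval_{(G')^m}$. Hence
\[
\acc(\eval_G)\le\acc(\eval_{G/G'})+\acc(\eval_{G'}).
\]
Induction along a composition series reduces the claim to the prime cases above.

\emph{Large primes.} Fix $D\ge2$, and use Lemma~\ref{lem:ball} with $\rho=p/2$. The set $T$ has a potential by Fact~\ref{fact:integer}, and it embeds in $\eval_{\F_p^D}$. Let $\mu$ be uniform on $T$. As $p\to\infty$,
\[
h\le\log V=D\log p-O_D(1),\qquad H(\mu)\ge2\log V-\tfrac{\lambda D}2-\log(2D)-o(1).
\]
Lemma~\ref{lem:entropy} therefore gives
\[
\acc(\eval_{\F_p})\le\Big(2-\frac{H(\mu)}{\log V}\Big)\log p\le\frac\lambda2+\frac{\log(2D)}D+o(1).
\]
Since $D$ can be taken arbitrarily large, the theorem follows.
\end{proof}

\end{document}
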